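\documentclass[11pt]{article}

\usepackage{amssymb}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{theorem}

\theorembodyfont{\rm}
\theoremstyle{change}

\newtheorem{thm}{Theorem\hskip 5mm}[section]
\newtheorem{cor}[thm]{Corollary\hskip 5mm}
\newtheorem{lem}[thm]{Lemma\hskip 5mm}
\newtheorem{note}[thm]{Note\hskip 5mm}

\newcommand{\qed}{{\unskip\nobreak\hfil\penalty 50\hskip 2em\hbox{}
 \nobreak\hfil$\square$\parfillskip=0pt\finalhyphendemerits=0\par}}

\def\Z{{\bf Z}}
\def\C{{\bf C}}
\def\SL{{\rm SL}}
\def\GL{{\rm GL}}
\def\PSL{{\rm PSL}}
\def\O{{\cal O}}
\def\M{{\cal M}}
\def\aa{{\mathfrak a}}

\begin{document}

\begin{center}
{\bf Ideals of the group algebra of the special linear group over
the integers}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

The subject of this paper is the ideal structure of the group
algebra $K\Gamma$, where $K$ is an arbitrary field and $\Gamma$ is
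$\PSL_n(\Z)$ or one of its arithmetic relatives. All ideals are
two-sided. An infinite dimensional algebra is {\em just infinite} if
each of its non-zero ideals has finite codimension.

For $n\geq 3$, every non-trivial normal subgroup of
$\Gamma=\PSL_n(\Z)$ has finite index. This was shown by Mennicke
[13] and by Bass, Lazard and Serre [2], and it is now a case of the
normal subgroup theorem of Margulis [12]. Put differently, an ideal
of $K\Gamma$ has finite codimension as soon as it contains an
element $1-g$ with $1\neq g\in\Gamma$. The problem is whether $1-g$
may be replaced by any non-zero element whatsoever. In other words,
is $K\Gamma$ just infinite?

The study of group algebras with few ideals goes back to a question
of Kaplansky, who asked for groups having a simple augmentation
ideal. Examples were produced by Bonvallet, Hartley, Passman and
Smith [5], and simple periodic linear groups were investigated by
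Hartley and Zalesskii [10]. Just infinite group algebras are
considered by Grigorchuk, Musat and R\o rdam [9]. They show that the
complex group algebra of the first Grigorchuk group is not just
infinite, although all proper quotients of this group are finite.
Thus the passage from normal subgroups to ideals is not a formal
one.

For lattices of higher rank, the closest results known to us concern
unitary representations. Bekka [3] classified the characters of
$\SL_n(\Z)$, $n\geq 3$, and Peterson and Thom [16] treated $\SL_2$
over rings of $S$-integers with infinitely many units. Boutonnet and
Houdayer [6] proved that every weakly mixing unitary representation
of a lattice in a higher rank simple Lie group with trivial center
weakly contains the regular representation. Such a representation is
therefore faithful on $\C\Gamma$. These arguments rest on
positivity, and do not apply to general ideals or to other fields.
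In a $p$-adic setting, Ardakov and Wadsley [1] proved that Verma
modules are faithful over Iwasawa algebras of characteristic 0. To
the best of our knowledge, the problem stated above has been open
for all lattices of higher rank, over every field.

We solve it for $\PSL_n(\Z)$ when $n\geq 4$. More generally, let
$\O$ be the ring of $S$-integers of a number field, and write
$\PSL_n(\O)$ for the quotient of $\SL_n(\O)$ by its center. Suppose
that
\begin{equation}
\label{hyp} \O=\Z\text{ and }n\geq 4,\qquad\text{or}\qquad \O\text{
has infinitely many units and }n\geq 3.
\end{equation}
We prove that $K\Gamma$ is just infinite for every subgroup $\Gamma$
of finite index in $\PSL_n(\O)$ and every field $K$. In particular,
the elements of $\Gamma$ act by linearly independent operators on
every infinite dimensional irreducible $K\Gamma$-module.

One part of the proof has an analogue in Szechtman's work [17] on the
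Steinberg lattice of $\GL_n(q)$. There submodules are controlled by
a theorem of Gelfand and Graev [8], according to which every
non-zero module has a line stable under the unitriangular group. To
find this line one restricts to the affine subgroup, separates the
eigenvalues of its translations, moves them by means of its linear
part, and goes down in rank. We perform a similar descent inside an
ideal, with eigenvalues that lie in a group algebra rather than in
$K$. It ends with a non-zero element of the ideal supported on a
single root subgroup. Bounded generation then forces the codimension
to be finite.

One step that costs nothing for modules becomes the main difficulty
for ideals: a non-zero ideal could well have zero intersection with
the group algebra of the affine subgroup. Over $\Z$ we exclude this
by a count. A typical matrix in $\SL_2(\Z)$ can be cut into two
factors in many ways with little loss of size. Each cut produces a
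linear relation modulo the ideal, and these relations involve, up to
a commutative group of translations, not many more unknowns than
there are matrices. A sampling argument, borrowed from the work of
Katz and Trevisan [11] on locally decodable codes, then shows that
the matrices themselves are dependent.

Our method falls short for $\PSL_3(\Z)$, and we do not treat the
rings of integers of imaginary quadratic fields or the case $n=2$.
We expect the group algebra of $\PSL_3(\Z)$ to be just infinite as
well. The one missing step is described in note \ref{three}.

\section{The underlying subgroups}

Let $F\subset\C$ be a number field with ring of integers $\O_0$. Let
$S$ be a finite set of places of $F$ that includes the archimedean
ones, and let $\O$ be the ring of $S$-integers. We fix $n\geq 3$ and
set $G=\SL_n(\O)$. This group contains $\SL_n(\Z)$, so $G$ and all
of its subgroups of finite index are Zariski dense in $\SL_n(\C)$.

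For $i\neq j$ and $a\in\O$ we let $t_{ij}(a)=1+aE^{ij}$, where
$E^{ij}$ is a matrix unit. These matrices form the root subgroup
$U_{ij}$. Since $n\geq 3$, there is a signed permutation matrix in
$G$ that conjugates $t_{ij}(a)$ into $t_{1n}(a)$ for all $a$.

Given $1\leq k<n$, put $d=n-k$. For matrices $Y$ and $X$ of
respective sizes $d\times k$ and $k\times d$, let
$$
y(Y)=\left(\begin{array}{cc} 1 & 0\\ Y & 1\end{array}\right),\qquad
x(X)=\left(\begin{array}{cc} 1 & X\\ 0 & 1\end{array}\right).
$$
The pairs $(y(Y),x(X))$ with entries in $\O$ form a torsion free
abelian group $C_k$. It acts on $G$ by
$$
(y,x)\cdot g=ygx,
$$
and every ideal of $KG$ is a $KC_k$-submodule. Recall that the group
algebra of a torsion free abelian group is an integral domain.

Write $b(g)$ for the upper left $k\times k$ block of $g\in G$. If
$b=b(g)$ has non-zero determinant, there is a unique factorization
\begin{equation}
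\label{gauss} g=y(Y)\left(\begin{array}{cc} b & 0\\ 0 &
e\end{array}\right)x(X)
\end{equation}
over $F$, and the entries of $Y$ and $X$ lie in $(\det b)^{-1}\O$.
The group $C_k$ leaves $b$ and $e$ unchanged, and adds matrices over
$\O$ to $Y$ and $X$. In particular, it acts freely on the orbit of
$g$.

We place $L_k=\SL_k(\O)$ in the upper left corner of $G$, and define
$$
\Sigma_k=C_k\cdot L_k.
$$
Distinct elements of $L_k$ lie in distinct $C_k$-orbits. For any
subset $\Sigma$ of $G$, its $K$-span is denoted by $K\Sigma$.

An element of $KG$ will be called {\em reduced} if it is not zero
and no two distinct matrices in its support are proportional. An
ideal containing a reduced element also contains one of the form
\begin{equation}
\label{alpha} \alpha=1+a_1g_1+\cdots+a_mg_m,\qquad a_i\in K^*,
\end{equation}
where $g_0=1,g_1,\dots,g_m$ are pairwise non-proportional.

\begin{lem}
\label{general} Fix $k$. After replacing the element (\ref{alpha})
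by a $G$-conjugate, we may assume that: (a) $\det b(g_i)\neq 0$ for
all $i$; (b) the first columns of $g_0,\dots,g_m$ are pairwise
non-proportional.
\end{lem}

\noindent{\it Proof.} Each requirement on the matrices $\gamma
g_i\gamma^{-1}$ is a Zariski open condition on $\gamma\in\SL_n(\C)$.
The condition in (a) can be met for any given $i$ by making $g_i$
triangular. The condition in (b), for a given pair $i\neq j$, says
that the first column of $\gamma^{-1}$ is not an eigenvector of the
non-scalar matrix $g_j^{-1}g_i$, so it can be met as well. As
$\SL_n(\C)$ is irreducible and $G$ is dense, some $\gamma\in G$
meets all of them.\qed

\section{A descent after Gelfand and Graev}

The following lemma takes the place of the decomposition into
eigenspaces used in section 3 of [17]. Devices of this kind are
familiar from the intersection theorems for group rings (see chapter
9 of [15]). For invariant ideals of abelian group algebras, compare
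Bergman [4].

\begin{lem}
\label{separate} Let $D$ be a torsion free abelian group acting
freely on a set $\Sigma$. Let $s$ be a permutation of $\Sigma$ that
commutes with $D$ and satisfies
$$
s(\omega)=t(\omega)\omega,\quad t(\omega)\in D,\qquad
\omega\in\Sigma.
$$
Let $M$ be a subspace of $K\Sigma$ stable under $D$ and $s$, and let
$0\neq v\in M$. Write $v=\sum_{\tau\in T}v_\tau$, where $T$ is the
set of values of $t$ on the support of $v$, and $v_\tau$ is the part
of $v$ on which $t=\tau$. Then, for each $\tau\in T$,
\begin{equation}
\label{eigen} \prod_{\tau'\in T\setminus\{\tau\}}(\tau-\tau')\,v_\tau
\end{equation}
is a non-zero element of $M$, and $t=\tau$ on its support.
\end{lem}

\noindent{\it Proof.} We have $sv_\tau=\tau v_\tau$, and $s$
commutes with $KD$. Hence (\ref{eigen}) is the result of applying
$\prod_{\tau'\neq\tau}(s-\tau')$ to $v$, so it belongs to $M$. It is
not zero because $K\Sigma$ is a free module over the domain $KD$.
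Its support lies in the $D$-orbits that meet the support of
$v_\tau$, and $t$ is constant on $D$-orbits.\qed

\begin{thm}
\label{descent} Let $I$ be an ideal of $KG$, and suppose that $I\cap
K\Sigma_k\neq(0)$ for some $k$ with $1\leq k\leq n-2$. Then $I\cap
KU_{1n}\neq(0)$.
\end{thm}

\noindent{\it Proof.} Let $A$ be the affine subgroup of $G$, formed
by the matrices with last row $(0,\dots,0,1)$. Let $H\cong\O^{n-1}$
be its group of translations. We apply lemma \ref{separate} in three
settings, always with $M=I\cap K\Sigma$.

We first show that $I\cap KA\neq(0)$. Take $\Sigma=\Sigma_k$, and
let $s$ be conjugation by $t_{k+1,n}(1)$. This makes sense because
$d=n-k\geq 2$. The matrix $t_{k+1,n}(1)$ commutes with $L_k$, so
$$
s\bigl(y(Y)\,l\,x(X)\bigr)=y(Y+E^{1d}Y)\,l\,x(X-XE^{1d}),\qquad l\in
L_k,
$$
where $E^{1d}$ has size $d\times d$. Let $D$ be the subgroup of
$C_k$ on which the last row of $Y$ and the first column of $X$
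vanish. Then $s$ commutes with $D$, and
$$
t\bigl(y(Y)\,l\,x(X)\bigr)=\bigl(y(E^{1d}Y),x(-XE^{1d})\bigr)\in D.
$$
The lemma gives a non-zero element of $I\cap K\Sigma_k$ on whose
support the last row of $Y$ is constant. Multiplying on the left by
a suitable $y(Y_0)$, we may take this row to be zero. Since
$$
y(Y)\,l\,x(X)=\left(\begin{array}{cc} l & lX\\ Yl &
1+YlX\end{array}\right),
$$
the support is then contained in $A$.

We next show that $I\cap KH\neq(0)$. Let $0\neq v\in I\cap KA$.
Denote the linear part of $g\in A$ by $g'\in\SL_{n-1}(\O)$, and the
translation by $w\in\O^{n-1}$ by $h_w$. We have
$$
h_w\,g\,h_w^{-1}=h_{w-g'w}\,g.
$$
Choose $w$ so that the finitely many linear parts occurring in the
support of $v$ send $w$ to distinct vectors. Take $\Sigma=A$, let
$D=H$ act by left multiplication, and let $s$ be conjugation by
$h_w$. Each $v_\tau$ is supported on a single coset of $H$, and
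hence so is (\ref{eigen}). Translating this coset to $H$ proves the
claim.

Finally, let $H_j=U_{1n}U_{2n}\cdots U_{jn}$, so that $H_{n-1}=H$
and $H_1=U_{1n}$. Suppose that $I\cap KH_j\neq(0)$ with $2\leq j\leq
n-1$. Take $\Sigma=H_j$ and $D=H_{j-1}$, and let $s$ be conjugation
by $t_{1j}(1)$. Then $t(h_w)=t_{1n}(w_j)$. We obtain a non-zero
element of $I$ supported on one coset of $H_{j-1}$, whence $I\cap
KH_{j-1}\neq(0)$. The theorem follows by descending induction on
$j$.\qed

\section{Ideals that meet a root subgroup}

We will use two published results. The first is bounded generation:
for $n\geq 3$ there is an integer $\nu$, depending on $n$ and $\O$,
such that every element of $\SL_n(\O)$ is a product of at most $\nu$
matrices $t_{ij}(a)$. This is due to Carter and Keller [7] for rings
of integers, and to Tavgen' [18] for rings of $S$-integers. The
second is a lemma of Neumann [14]: if a group is the union of $r$
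cosets of subgroups, then one of these subgroups has index at most
$r$.

\begin{thm}
\label{root} Let $I$ be an ideal of $KG$ such that $I\cap
KU_{1n}\neq(0)$. Then $I$ has finite codimension.
\end{thm}

\noindent{\it Proof.} Let $B$ be the group algebra over $K$ of the
additive group of $\O$, with basis $[a]$, $a\in\O$. The map
$[a]\mapsto t_{ij}(a)$ pulls $I$ back to an ideal $\aa$ of $B$,
which is not zero and does not depend on $(i,j)$. By bounded
generation, $KG/I$ is spanned by the products of at most $\nu$
elements taken from the images of the algebras $KU_{ij}$. It is
therefore enough to show that $B/\aa$ is finite dimensional. This is
clear when $\O=\Z$, as $B$ is then a ring of Laurent polynomials in
one variable.

In general, we may assume $\aa\neq B$. Take $0\neq f\in\aa$, and let
$c_0$ be one of the $r+1$ elements of $\O$ in its support. Here
$r\geq 1$. For $b,c\in\O$ we have
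$$
t_{23}(b)\,t_{12}(c)\,t_{23}(b)^{-1}=t_{13}(-bc)\,t_{12}(c).
$$
Let $b\neq 0$. Apply lemma \ref{separate} to the image of $f$ in
$KU_{12}$, with $\Sigma=U_{13}U_{12}$, $D=U_{13}$ and $s$ equal to
conjugation by $t_{23}(b)$. After removing invertible factors from
(\ref{eigen}) we find that
\begin{equation}
\label{product} ([bc_1]-1)\cdots([bc_r]-1)\in\aa,\qquad b\in\O,
\end{equation}
where $c_1,\dots,c_r$ are the differences $c-c_0$ with $c\neq c_0$
in the support of $f$. The case $b=0$ is trivial. Multiplying the
$c_j$ by a common positive integer, we may assume that they are
non-zero elements of $\O_0$.

Let $B_0$ be the image in $B/\aa$ of the span of all $[a]$, $a\in
\O_0$. It is a finitely generated commutative algebra. A
$K$-homomorphism from $B_0$ to an algebraic closure of $K$ is
determined by a character $\chi$ of the additive group $\O_0$. By
(\ref{product}), $\O_0$ is the union of the $r$ subgroups
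$\{b\,|\,\chi(bc_j)=1\}$. One of them has index at most $r$, so
$\chi$ is trivial on $r!\,c_1\cdots c_r\O_0$. There are only
finitely many such characters, and therefore $B_0$ is finite
dimensional.

Since the class group of $F$ is finite, $\O=\O_0[\epsilon^{-1}]$ for
some $\epsilon\in\O_0$ that is a unit of $\O$. Conjugation by
${\rm diag}(\epsilon,1,\epsilon^{-1},1,\dots,1)$ on $U_{12}$ shows
that the automorphism $[a]\mapsto[\epsilon a]$ of $B$ preserves
$\aa$. Hence the images in $B/\aa$ of the group algebras of
$\O_0\subseteq\epsilon^{-1}\O_0\subseteq\epsilon^{-2}\O_0\subseteq\cdots$
all have the dimension of $B_0$. Their union is $B/\aa$, so
$B/\aa=B_0$.\qed

\section{Starting the descent I: the rational integers}

In this section $\O=\Z$ and $k=2$. For a $2\times 2$ matrix $w$, let
$\|w\|$ be the sum of the absolute values of its entries. This norm
is submultiplicative. Let $\M$ be the submonoid of $L_2=\SL_2(\Z)$
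generated by
$$
\rho=\left(\begin{array}{cc} 1 & 1\\ 0 & 1\end{array}\right),\qquad
\sigma=\left(\begin{array}{cc} 1 & 0\\ 1 & 1\end{array}\right).
$$
It is free on these generators, so its elements may be treated as
words. By a {\em cut} of $w\in\M$ we mean a factorization $w=hh'$ in
$\M$ such that the word $h$ ends in $\rho\sigma$.

\begin{lem}
\label{count} (a) If $w=hh'$ is a cut, then $\|h\|\,\|h'\|\leq
3\|w\|$. If $w=h_1h_1'=h_2h_2'$ are distinct cuts and $h_1$ is
shorter than $h_2$, then all entries of $h_1^{-1}h_2$ are positive.

(b) Let $N\geq 1$. For all sufficiently large $T$, at least $T^2/4$
elements of $\M$ have norm at most $T$ and possess at least $N$
cuts.

(c) Let $\Delta$ be a non-zero integer and let $T\geq 1$. The number
of $2\times 2$ integer matrices of determinant $\Delta$ and norm at
most $T$ does not exceed $(16|\Delta|+8)T^2$.
\end{lem}

The proof is elementary and is deferred to the last section.

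\begin{thm}
\label{integers} Let $\O=\Z$ and $n\geq 3$. If an ideal $I$ of $KG$
contains a reduced element, then $I\cap K\Sigma_2\neq(0)$.
\end{thm}

\noindent{\it Proof.} Take $\alpha\in I$ as in (\ref{alpha}),
satisfying the conclusions of lemma \ref{general}. The result is
clear if $m=0$, so assume $m\geq 1$. Set $b_i=b(g_i)$ and
$\Delta_i=\det b_i\neq 0$.

We need $b_i$ to be non-scalar for $1\leq i\leq m$. This can be
arranged in the same conjugation as lemma \ref{general}. Indeed, the
non-vanishing of the $(2,1)$ entry of $\gamma g_i\gamma^{-1}$ is one
more open condition on $\gamma$, and it is met by passing to a basis
of the form $v,g_iv,\dots$.

Each of $b_1,\dots,b_m$ now has at most two real eigenlines. The
matrix $\sigma^j$ sends vectors with positive coordinates to vectors
of finite slope greater than $j$. Replacing $\alpha$ by
$\sigma^{-j}\alpha\sigma^j$, with $j$ large, we may thus assume that
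none of $b_1,\dots,b_m$ has an eigenvector with positive
coordinates. A matrix with positive entries has a one dimensional
eigenspace spanned by such a vector, and this line is preserved by
everything that commutes with the matrix. Consequently
\begin{equation}
\label{nocomm} b_ic\neq cb_i\quad\text{whenever }1\leq i\leq
m\text{ and }c\text{ has positive entries}.
\end{equation}

Let $Q$ be the field of fractions of $KC_2$, and consider the
$Q$-vector space
$$
V=Q\otimes_{KC_2}(KG/I).
$$
Write $\overline{g}$ for the image of $g\in G$ in $V$. Matrices in
the same $C_2$-orbit have images that span the same subspace. It
suffices to prove that the family $\overline{w}$, $w\in L_2$, is
linearly dependent. For then there are $\beta_w\in KC_2$, not all
zero, with $\sum\beta_w\cdot w\in I$. This element of $K\Sigma_2$ is
not zero, since the $w$ lie in distinct free orbits.

For $h,h'\in L_2$ we have $h\alpha h'\in I$, that is,
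\begin{equation}
\label{relation} \overline{hh'}=-\sum_{i=1}^m
a_i\,\overline{hg_ih'}.
\end{equation}
For $T\geq 1$ and $1\leq i\leq m$, let $\Omega_i$ be the set of
$C_2$-orbits of the matrices $hg_ih'$, where $h,h'\in L_2$ and
$\|h\|\,\|h'\|\leq 3T$. In the factorization (\ref{gauss}) of
$hg_ih'$, the block $e$ is that of $g_i$. The block $b$ is
$hb_ih'$, an integer matrix of determinant $\Delta_i$ and norm at
most $3\|b_i\|T$. The $4(n-2)$ entries of $Y$ and $X$ lie in
$\Delta_i^{-1}\Z$, and only their classes modulo $\Z$ affect the
orbit. Lemma \ref{count}(c) therefore gives
\begin{equation}
\label{few} |\Omega_1|+\cdots+|\Omega_m|\leq\kappa T^2,
\end{equation}
where $\kappa$ depends on $\alpha$ but not on $T$.

Choose first $0<\varepsilon<1$ with $\varepsilon\kappa<1/8$, then
$N$ with $(1-\varepsilon^m)^N<1/2$, and then $T$ large enough for
lemma \ref{count}(b). Let $W$ be the set of $w\in\M$ that have norm
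at most $T$ and at least $N$ cuts, so that $|W|\geq T^2/4$.

For each $w\in W$ fix $N$ distinct cuts $w=h_rh_r'$, $1\leq r\leq
N$. By lemma \ref{count}(a), the orbit of $h_rg_ih_r'$ belongs to
$\Omega_i$. We claim that, for fixed $w$ and $i$, these $N$ orbits
are distinct. Suppose that $h_r$ is shorter than $h_{r'}$ and put
$c=h_r^{-1}h_{r'}$. Then $c$ has positive entries, $h_r'=ch_{r'}'$,
and
$$
b(h_rg_ih_r')=h_r\,b_ic\,h_{r'}',\qquad
b(h_{r'}g_ih_{r'}')=h_r\,cb_i\,h_{r'}'.
$$
These blocks differ by (\ref{nocomm}), which proves the claim.

Now select each member of the disjoint union of
$\Omega_1,\dots,\Omega_m$ independently, with probability
$\varepsilon$. Call $w\in W$ {\em covered} if there is an $r$ such
that, for every $i$, the orbit of $h_rg_ih_r'$ is selected in
$\Omega_i$. For a given $r$ this event has probability
$\varepsilon^m$. By the claim, the events belonging to the $N$
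values of $r$ are independent. Hence $w$ fails to be covered with
probability $(1-\varepsilon^m)^N$.

If $w$ is covered, then (\ref{relation}) puts $\overline{w}$ in the
span of the selected orbits, each of which spans a space of
dimension at most one. So, whatever the selection, the dimension of
the span of all $\overline{w}$, $w\in W$, is at most the number of
selected orbits plus the number of $w$ that are not covered. Taking
expectations and using (\ref{few}), we see that this dimension is at
most
$$
\varepsilon\kappa T^2+(1-\varepsilon^m)^N|W|<T^2/8+|W|/2\leq|W|.
$$
Thus the family $\overline{w}$, $w\in W$, is linearly dependent.\qed

\begin{note}
\label{three} Theorem \ref{integers} includes the case $n=3$.
However, theorem \ref{descent} with $k=2$ requires a transvection
that commutes with $L_2$, and $\SL_3(\Z)$ has none. This is the only
point at which the proof for $\O=\Z$ uses $n\geq 4$.
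\end{note}

\section{Starting the descent II: infinitely many units}

When $\O$ has infinitely many units no counting is needed, and we
may take $k=1$. As in [16], the extra room is provided by the
diagonal subgroup.

\begin{thm}
\label{units} Suppose that $\O$ has infinitely many units. If an
ideal $I$ of $KG$ contains a reduced element, then $I\cap
K\Sigma_1\neq(0)$.
\end{thm}

\noindent{\it Proof.} Take $\alpha\in I$ as in (\ref{alpha}),
satisfying the conclusions of lemma \ref{general} for $k=1$, and put
$a_0=1$. Let $Y_i$ and $X_i$ be the components of $g_i$ in
(\ref{gauss}). By lemma \ref{general}(b) the vectors
$Y_0,\dots,Y_m$ are distinct.

The ring $\O$ has a unit of infinite order, and its proper quotients
are finite. Hence it has a unit $\eta$ of infinite order that is
congruent to 1 modulo $b(g_0)\cdots b(g_m)$. Set $\lambda=\eta^n$
and $s={\rm diag}(\eta^{1-n},\eta,\dots,\eta)\in G$. For $j\geq 0$
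we have
$$
s^jg_is^{-j}=z_{ij}\cdot g_i,\qquad
z_{ij}=\bigl(y((\lambda^j-1)Y_i),\,x((\lambda^{-j}-1)X_i)\bigr).
$$
Our choice of $\eta$ ensures that $z_{ij}\in C_1$. Conjugating
$\alpha$ by $s^j$ gives
$$
\sum_{i=0}^m z_{ij}\cdot a_ig_i\in I.
$$
Use these relations for $j=0,J,2J,\dots,mJ$, where $J$ is a positive
integer. As $KC_1$ is commutative and $a_0g_0=1$, Cramer's rule
yields
$$
\delta\cdot 1\in I,\qquad \delta=\det\,(z_{i,rJ})_{0\leq i,r\leq
m}\in KC_1.
$$

It remains to choose $J$ so that $\delta\neq 0$. The term of
$\delta$ indexed by a permutation $\pi$ of $\{0,\dots,m\}$ is, up to
sign, an element of $C_1$ whose $Y$-component is
$\sum_r(\lambda^{rJ}-1)Y_{\pi(r)}$. If two permutations
$\pi\neq\pi'$ produce the same element, then
\begin{equation}
\label{lacunary} \sum_{r=0}^m\lambda^{rJ}(Y_{\pi(r)}-Y_{\pi'(r)})=0.
\end{equation}
Since the $Y_i$ are distinct, (\ref{lacunary}) is a non-trivial
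polynomial equation in $\lambda^J$. There are finitely many pairs
$\pi,\pi'$, and $\lambda$ has infinite order, so for large $J$ none
of these equations holds. No two terms of $\delta$ can then cancel.
Therefore $\delta\cdot 1$ is a non-zero element of $I\cap
K\Sigma_1$.\qed

\section{Just infinite group algebras}

We assume (\ref{hyp}) throughout this section, and $K$ remains an
arbitrary field.

\begin{thm}
\label{reduced} Every ideal of $K\SL_n(\O)$ that contains a reduced
element has finite codimension. Consequently $K\PSL_n(\O)$ is just
infinite.
\end{thm}

\noindent{\it Proof.} By theorem \ref{integers} or theorem
\ref{units}, such an ideal has non-zero intersection with
$K\Sigma_k$ for some $k\leq n-2$. Theorems \ref{descent} and
\ref{root} then show that its codimension is finite. A non-zero
element of $K\PSL_n(\O)$ lifts to a reduced element of $KG$, on
choosing one representative for each member of its support. So the
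first assertion applies to the inverse image of any non-zero ideal
of $K\PSL_n(\O)$.\qed

\bigskip

The extension to subgroups of finite index uses a standard argument
from the theory of group rings (cf. chapter 4 of [15]), which we
include for completeness. Write $P=\PSL_n(\O)$.

\begin{lem}
\label{linear} Let $N$ be a subgroup of finite index in $P$, and let
$\alpha,\beta$ be non-zero elements of $KP$.

(a) There is $x\in N$ such that $\alpha x\beta\neq 0$.

(b) If $\alpha$ and $\beta$ have disjoint supports, there is $x\in
N$ such that $\alpha x\beta\neq\beta x\alpha$.
\end{lem}

\noindent{\it Proof.} The center of $G$ is finite, and a matrix that
commutes with a subgroup of finite index in $G$ is scalar, by
Zariski density. Hence the centralizer in $N$ of a non-trivial
element of $P$ has infinite index.

Fix $g$ in the support of $\alpha$ and $h$ in the support of
$\beta$. If (a) or (b) fails, then for every $x\in N$ the term $gxh$
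is cancelled by some other term. This means that $gxh=g'xh'$, where
$g',h'$ lie in the union of the two supports and $g'\neq g$. Thus
$x^{-1}(g'^{-1}g)x=h'h^{-1}$. For fixed $g',h'$, the solutions $x\in
N$ lie in one coset of the centralizer of $g'^{-1}g\neq 1$. So $N$
is covered by finitely many cosets of subgroups of infinite index,
against Neumann's lemma.\qed

\begin{thm}
\label{main} Let $\Gamma$ be a subgroup of finite index in
$\PSL_n(\O)$. Then $K\Gamma$ is just infinite.
\end{thm}

\noindent{\it Proof.} Let $J$ be a non-zero ideal of $K\Gamma$, and
let $N\subseteq\Gamma$ be a normal subgroup of finite index in $P$.
Choose a non-zero element of $J$ whose support meets as few cosets
of $N$ as possible. After a translation it has the form
$\alpha+\beta$, where $0\neq\alpha\in KN$ and the support of $\beta$
is disjoint from $N$. For $x\in N$ the element
$$
\alpha x(\alpha+\beta)-(\alpha+\beta)x\alpha=\alpha x\beta-\beta
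x\alpha
$$
lies in $J$ and involves fewer cosets, so it is zero. Lemma
\ref{linear}(b) gives $\beta=0$. Hence $J_0=J\cap KN$ is a non-zero
ideal of $KN$.

The ideal $J_0$ has finitely many $P$-conjugates. Their product is
not zero by lemma \ref{linear}(a), and so neither is their
intersection $J_1$. Now $J_1KP$ is a non-zero ideal of $KP$ that
meets $KN$ in $J_1$. By theorem \ref{reduced}, $J_1$ has finite
codimension in $KN$. Since $J$ contains $J_1K\Gamma$, it has finite
codimension in $K\Gamma$.\qed

\begin{cor}
Let $\Gamma$ be as in theorem \ref{main}.

(a) Let $M$ be a $K\Gamma$-module that is not a sum of finite
dimensional submodules. Then the operators by which the elements of
$\Gamma$ act on $M$ are linearly independent over $K$. This applies
to every infinite dimensional irreducible module, and to the
permutation module on the cosets of any subgroup of infinite index.

(b) The algebra $K\Gamma$ satisfies the ascending chain condition on
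ideals.
\end{cor}

\noindent{\it Proof.} If the annihilator of $M$ is not zero, then
$M$ is a module for a finite dimensional algebra, and each of its
vectors generates a finite dimensional submodule. This proves (a).
As for (b), an ascending chain stabilizes once it reaches an ideal
of finite codimension.\qed

\section{Proof of the counting lemma}

\noindent{\it Proof of lemma \ref{count}.} On column vectors,
$\rho$ sends $(p,q)$ to $(p+q,q)$ and $\sigma$ sends it to
$(p,p+q)$. By the subtractive Euclidean algorithm, every pair of
coprime positive integers is the image of $(1,1)$ under exactly one
word in $\rho$ and $\sigma$. This confirms that $\M$ is free.
Moreover, if $w\in\M$ sends $(1,1)$ to $(p,q)$, then $\|w\|=p+q$.

(a) Write $h=h_0\rho\sigma$, and let $u,v>0$ be the column sums of
$h_0$. Since
$$
\rho\sigma=\left(\begin{array}{cc} 2 & 1\\ 1 & 1\end{array}\right),
$$
the column sums of $h$ are $2u+v$ and $u+v$. Both are at least
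$\|h\|/3$. All entries involved are non-negative, so
$\|hh'\|\geq\|h\|\,\|h'\|/3$.

For the second assertion, $c=h_1^{-1}h_2$ is a non-empty word. It is
not a single letter, because $h_1$ ends in $\sigma$ while $h_2=h_1c$
ends in $\rho\sigma$. Hence $c=c_0\rho\sigma$ with $c_0\in\M$. The
matrix $c_0$ has non-negative entries and no zero row, so $c$ has
positive entries.

(b) The number of pairs of coprime positive integers with $p+q\leq
T$ is asymptotic to $3T^2/\pi^2$, and $3/\pi^2>1/4$. It is thus
enough to show that only $o(T^2)$ elements of norm at most $T$ have
fewer than $N$ cuts.

Every occurrence of $\rho\sigma$ in a word determines a cut. A word
$w$ with fewer than $N$ cuts therefore consists of $j\leq 2N$
maximal runs of equal letters, say of lengths $e_1,\dots,e_j$. Apply
these runs to $(1,1)$, from right to left. A run of length $e$ adds
$e$ times a largest coordinate to the other coordinate. It follows
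that $\|w\|\geq e_1\cdots e_j$. For $j\geq 1$, the number of
$j$-tuples of positive integers with product at most $T$ is at most
$T(1+\log T)^{j-1}$, and each tuple corresponds to two words.
Summing over $j\leq 2N$ gives $o(T^2)$.

(c) Let $(p,q)$ be the first row of such a matrix, and put
$r=\max(|p|,|q|)$. Then $1\leq r\leq T$, and there are $8r$ integer
rows with a given value of $r$. Two admissible second rows differ by
an integer multiple of $(p,q)/\gcd(p,q)$. As $\gcd(p,q)$ divides
$\Delta$, this vector has an entry of absolute value at least
$r/|\Delta|$. So there are at most $2T|\Delta|/r+1$ second rows, and
the total number of matrices is at most
$$
\sum_{1\leq r\leq T}8r\left(\frac{2T|\Delta|}{r}+1\right)\leq
(16|\Delta|+8)T^2,
$$
as required.\qed

\medskip

\noindent{\bf{\Large References}}

\medskip

\small

\noindent [1] K. Ardakov and S. Wadsley, \emph{Verma modules for
Iwasawa algebras are faithful}, M\"unster J. Math. {\bf 7} (2014),
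5-26.

\noindent [2] H. Bass, M. Lazard and J.-P. Serre, \emph{Sous-groupes
d'indice fini dans $\SL(n,\Z)$}, Bull. Amer. Math. Soc. {\bf 70}
(1964), 385-392.

\noindent [3] B. Bekka, \emph{Operator-algebraic superrigidity for
$\SL_n(\Z)$, $n\geq 3$}, Invent. Math. {\bf 169} (2007), 401-425.

\noindent [4] G. M. Bergman, \emph{The logarithmic limit-set of an
algebraic variety}, Trans. Amer. Math. Soc. {\bf 157} (1971),
459-469.

\noindent [5] K. Bonvallet, B. Hartley, D. S. Passman and M. K.
Smith, \emph{Group rings with simple augmentation ideals}, Proc.
Amer. Math. Soc. {\bf 56} (1976), 79-82.

\noindent [6] R. Boutonnet and C. Houdayer, \emph{Stationary
characters on lattices of semisimple Lie groups}, Publ. Math. Inst.
Hautes \'Etudes Sci. {\bf 133} (2021), 1-46.

\noindent [7] D. Carter and G. Keller, \emph{Bounded elementary
generation of $\SL_n(\O)$}, Amer. J. Math. {\bf 105} (1983),
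673-687.

\noindent [8] I. M. Gelfand and M. I. Graev, \emph{Construction of
irreducible representations of simple algebraic groups over a finite
field}, Dokl. Akad. Nauk SSSR {\bf 147} (1962), 529-532.

\noindent [9] R. Grigorchuk, M. Musat and M. R\o rdam,
\emph{Just-infinite $C^*$-algebras}, Comment. Math. Helv. {\bf 93}
(2018), 157-201.

\noindent [10] B. Hartley and A. E. Zalesskii, \emph{On simple
periodic linear groups: dense subgroups, permutation
representations, and induced modules}, Israel J. Math. {\bf 82}
(1993), 299-327.

\noindent [11] J. Katz and L. Trevisan, \emph{On the efficiency of
local decoding procedures for error-correcting codes}, Proc. 32nd
ACM Symposium on Theory of Computing (2000), 80-86.

\noindent [12] G. A. Margulis, \emph{Discrete subgroups of
semisimple Lie groups}, Springer, Berlin, 1991.

\noindent [13] J. L. Mennicke, \emph{Finite factor groups of the
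unimodular group}, Ann. of Math. (2) {\bf 81} (1965), 31-37.

\noindent [14] B. H. Neumann, \emph{Groups covered by finitely many
cosets}, Publ. Math. Debrecen {\bf 3} (1954), 227-242.

\noindent [15] D. S. Passman, \emph{The algebraic structure of group
rings}, Wiley, New York, 1977.

\noindent [16] J. Peterson and A. Thom, \emph{Character rigidity for
special linear groups}, J. Reine Angew. Math. {\bf 716} (2016),
207-228.

\noindent [17] F. Szechtman, \emph{Modular reduction of the
Steinberg lattice of the general linear group}, arXiv, August 2013.

\noindent [18] O. I. Tavgen', \emph{Bounded generation of Chevalley
groups over rings of algebraic $S$-integers}, Math. USSR Izv. {\bf
36} (1991), 101-128.

\end{document}
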